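\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\BQ}{\mathbb Q}\nc{\BZ}{\mathbb Z}\nc{\BC}{\mathbb C}\nc{\BP}{\mathbb P}
\nc{\BF}{\mathbb F}\nc{\BA}{\mathbb A}
\nc{\sfe}{\mathsf e}\nc{\sG}{\mathsf G}\nc{\sh}{\mathsf h}\nc{\one}{\mathbf 1}
\nc{\CM}{\mathcal M}\nc{\CT}{\mathcal T}\nc{\CC}{\mathcal C}\nc{\CD}{\mathcal D}
\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CH}{\mathcal H}\nc{\CK}{\mathcal K}
\nc{\CO}{\mathcal O}\nc{\CW}{\mathcal W}\nc{\CY}{\mathcal Y}\nc{\CZ}{\mathcal Z}
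\nc{\Exc}{\on{Exc}}\nc{\Autom}{\on{Autom}}\nc{\Weil}{\on{Weil}}\nc{\DM}{\on{DM}}
\nc{\van}{\on{van}}\nc{\Inv}{\on{Inv}}\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}
\nc{\pr}{\mathrm{pr}}\nc{\eps}{\varepsilon}\nc{\ol}{\overline}\nc{\git}{/\!/}

\begin{document}

\title{On the independence of $\ell$ of the excursion action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the action of the excursion algebra on automorphic functions over a function field is rational and independent of $\ell$, for every split reductive group and every level. In particular, V.~Lafforgue's decomposition of cusp forms is independent of $\ell$, and excursion operators are diagonalizable on cusp forms.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Gaitsgory, Lin and Reeves \cite{GLR} have given the excursion algebra a rational structure that does not depend on $\ell$. Following V.~Lafforgue \cite[Conjecture 12.12]{VLaf}, they conjectured that the action on automorphic functions respects this structure, and they verified it for $GL_n$. We prove the conjecture for all split reductive groups, with no restriction on the curve, the level or the characteristic.

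The results are the following:
\begin{enumerate}
\item The action of the excursion algebra on compactly supported automorphic functions is defined over $\BQ(q^{1/2})$ and is independent of $\ell$;
\item The decomposition of cusp forms by Langlands parameters is defined over $\ol\BQ$, and companion parameters cut out the same summand;
\item Excursion operators are diagonalizable on cusp forms, and the decomposition is orthogonal.
\end{enumerate}

\ssec{The statements}

\sssec{}
Let $\ol X_0$ be a smooth, projective, geometrically connected curve over a field $\BF_q$ of characteristic $p$. Let $N\subset\ol X_0$ be a finite subscheme, $X_0$ its complement, and $X$ the base change of $X_0$ to $k:=\ol\BF_q$. Let $G$ be a split connected reductive group, and $\sG$ its dual group, split over $\BQ$. For a field $\Lambda$, set
$$\Autom_\Lambda:=\on{Funct}_c(\on{Bun}_{G,N}(\BF_q)/\Xi,\Lambda),$$
where $\Xi$ is either trivial or a cocompact lattice in the adelic center, as in \cite{VLaf}.

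Let $\sfe=\ol\BQ_\ell$, $\ell\neq p$, equipped with a square root $q^{1/2}$. To a function $f\in\CO(\sG^n)$ invariant under simultaneous conjugation, and to $\gamma\in\Weil(X)^n$, V.~Lafforgue and Xue \cite{VLaf,Xue} attach an excursion operator $S_{f,\gamma}$ on $\Autom_\sfe$. For points $b,b'$ of $\on{Bun}_{G,N}(\BF_q)/\Xi$, consider its matrix coefficient
$$m_\sfe(\gamma):=(S_{f,\gamma}\,\delta_b)(b').$$
It is invariant under simultaneous conjugation of $\gamma$.

\sssec{} \label{sss:Drinf}
Let $\hat\Pi_\sfe$ be the pro-semisimple completion of $\pi_1(X_0)$ over $\sfe$, and set $\CW_\sfe:=\hat\Pi_\sfe\times_{\hat\BZ}\BZ$. The Weil group maps to $\CW_\sfe$ with Zariski dense image.

Let $\iota:\sfe\to\sfe'=\ol\BQ_{\ell'}$ be an isomorphism of fields, where $\ell'\neq p$ may equal $\ell$. By \cite[Theorem 1.4.1]{Dr}, there is an $\iota$-semilinear isomorphism
$$\theta_\iota:\hat\Pi_\sfe\to\hat\Pi_{\sfe'}$$
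over $\pi_1(X_0)$ that preserves the image of every Frobenius element in $\hat\Pi\git\hat\Pi^\circ$. It is unique up to conjugation by the neutral component. The rational structure of \cite{GLR} is defined by these isomorphisms.

\begin{thm} \label{t:main}
Let $f$ be defined over $\BQ$.

\noindent{\em(a)} The function $m_\sfe$ extends to a regular function on $\CW_\sfe^n$.

\noindent{\em(b)} If $\iota$ matches the square roots of $q$, then $m_{\sfe'}(\theta_\iota(\gamma))=\iota(m_\sfe(\gamma))$ for all $\gamma\in\CW_\sfe^n(\sfe)$.
\end{thm}

\sssec{}
Let $\Exc(X,\sG)$ be the excursion algebra, with its model $\Exc(X,\sG)_\BQ$ and its action on $\Autom_\sfe$ as in \cite[Sect. 5.1]{GLR}. The following is the conjecture stated there.

\begin{cor} \label{c:rat}
Set $\Lambda=\BQ(q^{1/2})$. There is an action of $\Lambda\otimes\Exc(X,\sG)_\BQ$ on $\Autom_\Lambda$ that gives the action of $\Exc(X,\sG)$ on $\Autom_\sfe$ by extension of scalars, for every $\ell\neq p$. If the half-sum of positive roots is a weight of $G$, one can take $\Lambda=\BQ$.
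\end{cor}

The square root cannot be omitted in general, so the conjecture has to be read with this normalization. For $G=PGL_2$, the standard representation of $SL_2$ gives the Hecke operator $q_x^{-1/2}T_x$.

\sssec{}
Let $\Xi$ be a cocompact lattice, and let $\Autom_\sfe^{\on{cusp}}=\bigoplus_\sigma\mathfrak H_\sigma$ be V.~Lafforgue's decomposition. Each parameter $\sigma$ defines a homomorphism $\CW_\sfe\to\sG$. Its \emph{companion} is $\sigma^\iota:=\iota\circ\sigma\circ\theta_\iota^{-1}$.

\begin{cor} \label{c:cusp} \hfill

\noindent{\em(a)} Each $\mathfrak H_\sigma$ is defined over a number field, and $\iota(\mathfrak H_\sigma)=\mathfrak H_{\sigma^\iota}$ for $\iota$ as in Theorem \ref{t:main}(b).

\noindent{\em(b)} Each $S_{f,\gamma}$ acts on $\mathfrak H_\sigma$ as the scalar $f(\sigma(\gamma))$. Under any isomorphism $\sfe\simeq\BC$, the summands are orthogonal for the Petersson product.
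\end{cor}

\ssec{Earlier work}

\sssec{}
For $GL_n$, excursion operators are generated by Hecke operators, and this is how \cite{GLR} treats that case. For other groups, non-conjugate parameters can have the same Hecke eigenvalues \cite{Lar}. Hecke operators then do not determine the decomposition, and the conjecture was open; see also \cite[Conjecture 2.7.10]{GLaR1}. The diagonalizability in Corollary \ref{c:cusp}(b) was left open in \cite{VLaf}.

Richarz and Scholbach \cite{RS1,RS2} constructed the intersection motives of stacks of shtukas and the motivic Satake equivalence with this conjecture in view, and we use their work. The local counterpart of the conjecture is a theorem of Scholze \cite{Sch}.

\sssec{}
V.~Lafforgue also predicts that the parameters are motivic, that is, that their Frobenius eigenvalues are Weil numbers. This is a different question, about Hecke eigenvalues alone, and we do not address it. It is part of the Arthur--Ramanujan conjecture, on which see \cite{GLaR2} for the unramified case and \cite{OAI} for general level. We also do not treat non-split groups.

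\ssec{The method}

\sssec{}
We show that $m_\sfe$ is determined by its averages against traces of words in $\gamma$ and in auxiliary variables. Such an average is an intersection number on a stack of shtukas, with a projector onto monodromy invariants inserted.

The projector is not known to be algebraic. It is, however, \emph{motivated} in the sense of Andr\'e \cite{An}: it is built from algebraic cycles and inverses of Lefschetz operators. In characteristic $0$, statements of this kind are due to Andr\'e and to de Cataldo--Migliorini \cite{dCM}.

\sssec{}
In characteristic $p$, motivated intersection numbers are a priori only $\ell$-adic, so we have to prove that they are rational (Theorem \ref{t:R}). We use all the cohomology theories at once, including the crystalline one. These numbers then form a subring $R$ of the finite adeles.

The geometric input is that the determinant of a Lefschetz form is a rational multiple of a square \emph{in the motivated category}. As in Deligne's gcd theorem and in Gabber's work \cite{De,Ga}, we use large monodromy to control Frobenius on the vanishing cohomology.

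This produces many square roots in $R$, up to rational factors. By class field theory, a unit for which such roots can be extracted indefinitely is forced to be rational.

\ssec{Structure of the paper}

In Sect. \ref{s:mot} we deduce the rationality of motivated intersection numbers from a theorem on discriminants, which is proved in Sect. \ref{s:disc}. In Sect. \ref{s:av} we treat averages over monodromy. In Sect. \ref{s:sht} we apply this to shtukas. Theorem \ref{t:main} and its corollaries are proved in Sect. \ref{s:proof}.

\ssec{Conventions and notation}

Varieties are over $k$ unless they carry the subscript $0$. Cycles and motives have rational coefficients. We write $\DM(S)$ for the category of \'etale motives over $S$, and $h(Y)$ for the cohomological motive of $Y$. We put $M\{j\}:=M(j)[2j]$, and omit this twist when it is determined by degrees. Tensor categories obey the Koszul sign rule.

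\section{Motivated intersection numbers} \label{s:mot}

In this section we prove Theorem \ref{t:R}, assuming Theorem \ref{t:disc}.

\ssec{Statement of the result}

\sssec{}
For a prime $v$, let $H_v$ denote $v$-adic cohomology if $v\neq p$, and rational crystalline cohomology if $v=p$. By \cite{De,KM}, these theories satisfy the weak and hard Lefschetz theorems, and their K\"unneth projectors are given by the same cycles. Moreover, the characteristic polynomials of Frobenius and the graded ranks of a Chow motive are rational and independent of $v$.

\sssec{}
Consider the category whose objects are Chow motives over $k$, and whose morphisms are the families $(\phi_v)_v$ of maps on cohomology generated, under sums, compositions and tensor products, by:
\begin{itemize}
\item algebraic correspondences;
\item inverses of the Lefschetz isomorphisms $\omega^j:h^{d-j}(Y)\to h^{d+j}(Y)\{j\}$, for $Y$ smooth and projective of dimension $d$, and $\omega$ ample.
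\end{itemize}
Let $\CM$ be its idempotent completion. This is a rigid tensor category, graded by cohomological \emph{degree}. Identities in $\CM$ can be checked in the realizations.

Set $R:=\End_\CM(\one)$. Morphisms commute with the crystalline Frobenius, so the $p$-th component of an element of $R$ lies in $\BQ_p$. For a given $(Y,\omega)$ and almost all $\ell$, the groups $H^*(Y,\BZ_\ell)$ are torsion-free and satisfy hard Lefschetz \cite{Ga}. Hence $R$ is a subring of the ring $\BA_f$ of finite adeles of $\BQ$.

\begin{thm} \label{t:R}
We have $R=\BQ$.
\end{thm}

\ssec{Discriminants}

\sssec{} \label{sss:forms}
By a \emph{form} we mean an object of $\CM$ of degree $0$, with the same rank in all realizations, together with a symmetric isomorphism to its dual. Isometry classes of rank one forms make up a group killed by $2$. Divide it by the subgroup of the forms $(\one,c)$, $c\in\BQ^\times$. For a form $M$, let $[M]$ be the class of its top exterior power in the quotient.

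The class $[M]$ is additive in orthogonal sums. For an isotropic direct summand $M'$ of constant rank, $[M]=[M'^\perp/M']$. Finally, if $[M,B]=[M,B\circ u]$, then
\begin{equation} \label{e:square}
\det(u)\in\BQ^\times\cdot(R^\times)^2.
\end{equation}

\sssec{}
Let $Y$ be smooth and projective of odd dimension $n+1$, and let $\omega$ be ample. The \emph{Lefschetz form} $(h^n(Y),\omega)$ is given by $(\alpha,\beta)\mapsto\int\omega\alpha\beta$.

\begin{thm} \label{t:disc}
We have $[h^n(Y),\omega]=0$.
\end{thm}

\sssec{} \label{sss:P1}
Let $Y$ have even dimension $n$, and let $D$ be the class of a fiber of $Y\times\BP^1\to\BP^1$. In the form $(h^n(Y\times\BP^1),\omega+MD)$, the summand $h^{n-2}(Y)\cdot D$ is isotropic. The reduction by this summand is the primitive part of $h^n(Y)$, with $M$ times the cup product. So Theorem \ref{t:disc} for a given $n$ implies that this primitive part has class $0$.

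\ssec{Perturbing a Lefschetz form}

\begin{prop} \label{p:perturb}
Given $y_1,\dots,y_s\in R$, there is a choice of sign such that
$$1\pm\sum_j t_jy_j^2\in\BQ^\times\cdot(R^\times)^2$$
for all sufficiently small rational numbers $t_j\geq0$.
\end{prop}

\sssec{Step 1}
We find a connected smooth projective $Y$ of dimension $2d>0$, an ample class $\omega$, and $d$-cycles $a,a_1,\dots,a_s$ with two properties. First, $a_j=y_j\cdot a$ in every realization. Second, the primitive component $a^\pr$ has self-intersection $c\in\BQ^\times$.

Let $\lambda$ be a Lefschetz isomorphism. By Cramer's rule, $\lambda^{-1}\otimes\det(\lambda)$ is algebraic; in odd degree, $\det$ means the top symmetric power. Hence every morphism in $\CM$ becomes algebraic after tensoring with a product $\delta$ of such determinants.

Choose $\delta$ that works for all the $y_j$. View $\delta$ and $y_j\delta$ as cycle classes on a product $Y'$ of connected polarized varieties $Y_i$, with $\dim Y'>0$. For $r,u\geq0$ such that the result has middle degree, put
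$$Y=Y'\times\BP^r,\qquad a=\omega^u\delta\times[\BP^r],\qquad a_j=\omega^u(y_j\delta)\times[\BP^r].$$

The number $c$ depends only on the graded spaces $H_v(Y_i)$, with their Lefschetz operators and Poincar\'e pairings. Over $\BC$, such data are determined up to isomorphism by the Betti numbers. So $c$ is independent of $v$ and invariant under $\on{Aut}(\BC)$, hence rational.

For the same reason, we may compute $c$ in polarized real Hodge--Lefschetz modules with the same Betti numbers. These exist, since odd primitive Betti numbers are even. There $\delta$ is a non-zero real Hodge class. Choose $r$ so that $\delta$ has a non-zero component in the $\mathfrak{sl}_2$-isotypic part of highest weight $r$. Then $a^\pr\neq0$, and $c\neq0$ by the Hodge--Riemann relations.

\sssec{Step 2}
There are smooth connected subvarieties $Z_j\subset Y$ of dimension $d$ with $[Z_j]^\pr=m_ja_j^\pr$, $m_j\in\BQ^\times$. This is Kleiman's smoothing \cite{Kl}, whose argument we recall.

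Take a class in $K_0(Y)$ whose Chern character is a non-zero multiple of $a_j$. After adding line bundles proportional to $\omega$ and twisting, it becomes a very ample bundle $\CE$ of rank $e\geq d$. The class $c_d(\CE)$ is a non-zero multiple of $a_j$ modulo $\BQ\,\omega^d$.

Let $Z_j$ be the degeneracy locus of $e-d+1$ general sections. The corank two locus has codimension $2d+2$, so it is empty. Hence $Z_j$ is isomorphic to the zero locus of a general section of $\CE\boxtimes\CO(1)$ on $Y\times\BP^{e-d}$. This locus is smooth by Bertini, and connected by the Lefschetz theorem for ample bundles.

\sssec{Step 3}
Let $Z$ be a smooth connected subvariety of dimension $d$ in a smooth projective variety $P$ of dimension $2d+1$. We compute the form $B$ attached to $\omega-\eps E$ on the blow-up of $Z$, where $E$ is the exceptional divisor. We have
$$h^{2d}(\on{Bl}_ZP)=h^{2d}(P)\oplus\bigoplus_{i=1}^dE^i\cdot h^{2d-2i}(Z).$$
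Let $\varsigma_m\in\on{CH}^m(Z)$ be the direct image of $(E|_E)^{d+m}$, so that $\varsigma_0=(-1)^d$. Put $\beta=\sum\beta_m:=(\omega-\eps)\sum\varsigma_m$. Then
$$B(E^i\gamma,E^{i'}\gamma')=\int_Z\gamma\gamma'\beta_{i+i'-d}.$$
On the sum $K$ of the terms with $1\leq i\leq d-1$, this pairing is anti-triangular, with anti-diagonal $\beta_0$ times the cup product. So $K$ is a form, and it is orthogonal to $h^{2d}(P)$.

The orthogonal complement of $K$ in the exceptional part is spanned by the algebraic class $e=\sum_{m<d}E^{d-m}(\beta_0/\beta)_m$. For $\alpha\in h^{2d}(P)$ we have
$$B(\alpha,e)=\beta_0\langle\alpha,Z\rangle,\qquad B(e,e)=-\beta_0^2\int_Z\beta^{-1}.$$
As $\eps\to0$, the integral is asymptotic to $(-1)^{d+1}\eps^{-d-1}(\omega^d\cdot Z)$. So for small rational $\eps$, the form $B$ is the orthogonal sum of $K$, of a rational line, and of $h^{2d}(P)$ with the form
\begin{equation} \label{e:Schur}
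\int\omega\alpha\alpha'+c_Z\langle\alpha,Z\rangle\langle\alpha',Z\rangle,\qquad c_Z:=\Bigl(\int_Z\beta^{-1}\Bigr)^{-1}.
\end{equation}
The rational number $c_Z$ has sign $(-1)^{d+1}$. For several disjoint centers, the corrections add up.

\sssec{Step 4}
Let $N_j\geq0$ be even integers. Blow up $Y\times\BP^1$ along $N_j$ copies of each $Z_j$, all placed in distinct fibers.

Fix $t$ such that $t\omega$ is very ample and the ideals of the $Z_j$ twisted by $t\omega$ are globally generated. Then $t\omega+(\sum N_j)D-E$ is globally generated. So we can fix a small $\eps$, independently of the $N_j$, such that $\omega+MD-\eps E$ is ample for all $M\geq1+\sum N_j$.

By Theorem \ref{t:disc}, the resulting Lefschetz form has class $0$. The forms $K$ of Step 3 occur in isometric pairs. By \eqref{e:Schur} and Sect. \ref{sss:P1}, the primitive part of $h^{2d}(Y)$ has class $0$ for the form
$$M\langle\alpha,\alpha'\rangle+\Bigl(\sum_jN_jc_{Z_j}m_j^2y_j^2\Bigr)\langle\alpha,a^\pr\rangle\langle\alpha',a^\pr\rangle.$$
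Compare this with the case $N_j=0$. By \eqref{e:square},
$$1+c\sum_j\frac{N_j}M\,c_{Z_j}m_j^2y_j^2\in\BQ^\times\cdot(R^\times)^2.$$
The ratios $N_j/M$ are arbitrary small non-negative rational numbers. This proves Proposition \ref{p:perturb}. \qed

\ssec{Proof of Theorem \ref{t:R}}

\sssec{}
Let $R_+$ be the set of sums of squares in $R$. Let $R_{\on{bd}}$ be the set of $x$ such that $M\pm x\in R_+$ for some $M\in\BQ$. It is a subring, because
$$2(MM'\pm xx')=(M+x)(M'\pm x')+(M-x)(M'\mp x').$$
If $x^2\in R_{\on{bd}}$ then $x\in R_{\on{bd}}$, because $M+1\pm2x=(1\pm x)^2+(M-x^2)$.

\begin{lem} \label{l:root}
Let $x_1,\dots,x_r\in R_{\on{bd}}$. For all sufficiently small $t_i\in\BQ$, of either sign, the element $a=1+\sum t_ix_i$ lies in $\BQ^\times\cdot(R_{\on{bd}}^\times)^2$.
\end{lem}

\begin{proof}
Write the $M\pm x_i$ as sums of squares. Proposition \ref{p:perturb} applies to the elements
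$$1\pm\sum\bigl(s_i(M+x_i)+s'_i(M-x_i)\bigr),\qquad s_i,s_i'\geq0\text{ small}.$$
Fixing $s_i+s'_i$ and varying $s_i-s'_i$, we get $a=cu^2$ with $c\in\BQ^\times$ and $u\in R^\times$.

For small $t_i$ we have $2a-1\in R_+$. Hence $a^{-1}=a\cdot a^{-2}$ and $2-a^{-1}=(2a-1)a^{-1}$ lie in $R_+$. Thus $a^{\pm1}\in R_{\on{bd}}$, and therefore $u^{\pm1}\in R_{\on{bd}}$.
\end{proof}

\sssec{}
Let $\kappa$ be an even Dirichlet character of $2$-power order, viewed as a character of $\BA_f^\times/\BQ^\times$. We claim that $\kappa$ is trivial on $R_{\on{bd}}^\times$.

Let $L$ be the totally real field cut out by $\kappa$, and let $u\in R_{\on{bd}}^\times$. Choose $\vartheta\in L$ close to $1$ at one real place and close to $0$ at the others. Then
$$u^{-1}\cdot\on{Norm}_{L/\BQ}(\vartheta u+1-\vartheta)=1+\sum_{i=-1}^{[L:\BQ]-1}t_iu^i,$$
where the $t_i$ are rational and as small as we wish. By Lemma \ref{l:root}, this equals $cu_1^2$, with $c\in\BQ^\times$ and $u_1\in R_{\on{bd}}^\times$.

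In particular, $\vartheta u+1-\vartheta$ is a finite idele of $L$. By class field theory $\kappa$ kills its norm, so $\kappa(u)=\kappa(u_1)^{-2}$. Thus the finite $2$-group $\kappa(R_{\on{bd}}^\times)$ consists of squares, and is trivial.

\sssec{}
Write $u\in R_{\on{bd}}^\times$ as $ru'$, with $r\in\BQ^\times$ and $u'\in\hat\BZ^\times$. By the claim, the image of $u'$ in the maximal pro-$2$ quotient of $\hat\BZ^\times$ is $\pm1$. Since $\BZ_2^\times$ is a pro-$2$ group, the $2$-adic component $u_2$ equals $\pm r$. So $u_2$ is rational, and $|u_v|_v=|u_2|_v$ for every $v$.

Let $x\in R_{\on{bd}}$. By Lemma \ref{l:root}, $t-x\in R_{\on{bd}}^\times$ for all large $t\in\BQ$. Hence $x_2\in\BQ$, and $|t-x_v|_v=|t-x_2|_v$. Such $t$ are dense in $\BQ_v$, so $x_v=x_2$. Thus $R_{\on{bd}}=\BQ$.

\sssec{}
Let $x\in R$. Apply Proposition \ref{p:perturb} to the pair $(x,x^2)$. For small $t>0$, either $1+tx^2$ or $1-t^2x^4$ is a unit; in both cases $1+tx^2$ is a unit. Its inverse $u$ satisfies $u\in R_+$ and $1-u\in R_+$, so $u\in\BQ$. Hence $x^2\in\BQ$, and $x\in R_{\on{bd}}=\BQ$. \qed

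\section{Discriminants of Lefschetz forms} \label{s:disc}

This section proves Theorem \ref{t:disc}. We degenerate a hypersurface section into two components, and compare the determinants of vanishing cohomology before and after.

\ssec{A pencil}

\sssec{} \label{sss:ind}
We may assume that $Y$ is connected. We use induction on $n$, the case $n=0$ being clear. Let $n\geq2$.

If $T$ is smooth and projective of dimension $n-2$, then $[h^{n-2}(T)]=0$. Indeed, this form is the orthogonal sum of its primitive part, which is covered by Sect. \ref{sss:P1}, and of the Lefschetz form of a hyperplane section of $T$.

\sssec{}
Blowing up a point adds a rational line to the Lefschetz form. So we may assume that $b_n(Y)$ is even. Replace $\omega$ by a large even multiple of a very ample class proportional to it.

For a smooth member $Y'$ of $|\omega|$ or $|2\omega|$, we have an orthogonal decomposition $h^n(Y')=h^n(Y)\oplus\van(Y')$. By adjunction, the Euler number of $Y'$ is even. Hence $\van(Y')$ has even rank.

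\begin{lem} \label{l:Pf}
The smooth members $Y'$ with $[\van(Y')]=0$ are Zariski dense in $|\omega|$ and in $|2\omega|$.
\end{lem}

\begin{proof}
For hypersurface sections of even dimension $n\geq2$ and large degree, the geometric monodromy group of the universal family on $\van$ is the full orthogonal group \cite[Sect. 2.2]{Ka}. The rank is even, so this group has elements without the eigenvalues $\pm1$. By Chebotarev's theorem, for a dense set of $Y'$, the Frobenius $F$ on $\van(Y')\{n/2\}$ has no eigenvalue $\pm1$.

The operator $F-F^{-1}$ is skew-adjoint, and its determinant is a non-zero rational number $c$, the same for all $v$. Its Pfaffian is a morphism $\det\van(Y')\to\one$ in $\CM$, whose square is $\pm c$ times the form on the determinant.
\end{proof}

\sssec{}
Choose $Y_1,Y_2\in|\omega|$ and $Y_3\in|2\omega|$ as in the lemma, meeting transversally, with equations $s_1,s_2,s_3$. Put $T=Y_1\cap Y_2\cap Y_3$, and consider the pencil
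$$s_1s_2=t\,s_3.$$
The members of $|2\omega|$ that are neither smooth nor have a single ordinary quadratic singularity lie in codimension $\geq2$ \cite[Exp. XVII]{SGA7}. So for general $Y_3$, all singular fibers with $t\neq0$ have a single ordinary quadratic point.

Let $C\to\BP^1$ be a finite cover by a smooth connected curve. Let $\Sigma\subset C$ be the preimage of $\infty$ and of the singular values, and put $U=C-\Sigma$.

For a semistable model $\CY\to C$ and $x\in\Sigma$, let $\CY_x^{(1)}$ and $\CY_x^{(2)}$ be the disjoint unions of the components of $\CY_x$ and of their pairwise intersections. Let $\rho_x:h(\CY_x^{(1)})\to h(\CY_x^{(2)})$ be the difference of restrictions.

\begin{lem} \label{l:model}
One can choose $C$, and a projective strictly semistable model $\CY\to C$ of the pencil over $U$, without triple points, such that:

\noindent{\em(a)} The $\ell$-adic local system $\det\van$ on $U$ is trivial, for a given $\ell$;

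\noindent{\em(b)} The fibers over $\infty$ are $Y_3$. The fibers over $0$ are $Y_1\cup\on{Bl}_TY_2$, glued along $Y_1\cap Y_2$;

\noindent{\em(c)} In $\CM$, each $\rho_x$ is a split surjection onto a direct summand. The complement $Q_x$ has degree $n-1$ and constant rank.
\end{lem}

\begin{proof}
Near $t=0$, blow up the Weil divisor $Y_2\times\{0\}$ in the total space. This resolves the singularities along $T$ and gives the fiber in (b). In particular, the monodromy at $0$ is unipotent, and the quadratic character $\det\van$ is unramified there.

At an ordinary quadratic point, the family has the local equation $P(z_0)+Q(z_1,\dots,z_n)=0$. Here $Q$ is a non-degenerate quadratic form, and $P$ is a monic quadratic polynomial over the base. This holds also for $p=2$ \cite[Exp. XV]{SGA7}.

Choose $C$, \'etale over $0$, that splits these polynomials and trivializes $\det\van$. The equation becomes $z_0(z_0-\pi^e)+Q=0$, with $\pi$ a uniformizer. Blowing up the singular point $e$ times gives a chain of smooth components. Each double locus is the quadric $z_0^2+Q=0$, of odd dimension $n-1$, and is an exceptional divisor in the preceding component. The powers of its class span its cohomology in positive degrees. As the dual graph is a chain, $\rho_x$ is split surjective.

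Finally, let $x$ lie over $0$, and put $Y_{12}=Y_1\cap Y_2$. By the Lefschetz theorems, $h^b(Y_1)\to h^b(Y_{12})$ is split surjective for $b\neq n-1$, and split injective for $b=n-1$. In degree $n-1$, the images of $h^{n-1}(Y_2)$ and of $h^{n-3}(T)$ lie in the image of $h^{n-1}(Y)=h^{n-1}(Y_1)$, by weak Lefschetz. This gives (c).
\end{proof}

\ssec{Families with motivated coefficients}

\sssec{}
Let $\CT$ be the category of bounded complexes in $\CM$, up to homotopy. Its terms have a \emph{position} in the complex as well as a degree, and $\CT$ is the direct sum of its parts of given degree. The weight complex gives a symmetric monoidal exact functor from constructible motives over $k$ to $\CT$ \cite{Ao,Bo}.

The motive of a smooth variety lands in positions $\leq0$, and its motive with compact support in positions $\geq0$. For a motive over $k$, the Euler characteristic of its weight complex in degree $b$ is independent of $v$. It is computed by the weight $b$ part of the $\ell$-adic realization.

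\sssec{}
For $P\in\DM(U)$, denote by $\Gamma(P)$ and $\Gamma_c(P)$ the two direct images to the point. For $x\in\Sigma$, put $\chi_x(P)=i_x^*j_*P$, and let $\psi_x(P)$ be the unipotent nearby cycles. There are functorial triangles
\begin{equation} \label{e:tri}
\Gamma_c(P)\to\Gamma(P)\to\bigoplus_x\chi_x(P),\qquad\chi_x(P)\to\psi_x(P)\to\psi_x(P)(-1).
\end{equation}

Let $\sh\in\DM(U)$ be the direct image of the unit of $\CY_U$. We use the following standard facts about semistable families \cite[Sects. 10--11]{Ay}; see also \cite[Sect. 2.5]{AJ}. The lax monoidal functor $\psi_x$ is monoidal on the tensor powers of $\sh$. There is a triangle
\begin{equation} \label{e:van}
h(\CY_x)\to\psi_x(\sh)\to h(\CY_x^{(2)})\{-1\}[1].
\end{equation}
Its first arrow is multiplicative, and is compatible with the trace maps.

\sssec{}
Set
$$\CC:=\DM(U)\underset{\DM(k)}\otimes\on{Ind}(\CT).$$
The functors above are continuous and $\DM(k)$-linear. So they extend to $\CC$, together with the triangles \eqref{e:tri}, and $\Gamma$ remains right adjoint to pullback. Objects of $\CM$ give constant objects of $\CC$.

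\sssec{} \label{sss:V}
Let $A\subset h(Y)$ be the sum of the $\omega^j\cdot h^i(Y)^\pr$ with $i+j\leq n$. The pairing $\int\omega\alpha\beta$ is non-degenerate on $A$. Hence restriction makes $A$ an orthogonal direct summand of $\sh$ in $\CC$. Let $V$ be the complement, twisted by $\{n/2\}$. Its fibers are the forms $\van$; let $m$ be their rank.

We claim that multiplication by $\omega$ preserves $V$. By self-adjointness, it suffices to treat $A$. So we must show that $\omega^{n+1-i}h^i(Y)^\pr$ restricts to zero in $\sh$, for $i\leq n$.

On $\CY_U$, the class $\omega$ is that of the constant subfamily with fiber $Y_{13}=Y_1\cap Y_3$. So it is enough that $\omega^{n-i}h^i(Y)^\pr$ restrict to zero on $Y_{13}$. In this degree the Gysin map from $Y_{13}$ to $Y$ is injective, by weak Lefschetz, and $\omega^{n-i+2}$ kills $h^i(Y)^\pr$. This proves the claim.

\begin{lem} \label{l:limit}
For $x\in\Sigma$, we have
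$$\psi_x(V)\simeq V_x^{-1}[1]\oplus V_x^0\oplus V_x^1[-1],$$
where $V_x^a\in\CM$ has degree $-a$ and constant rank. The ranks add up to $m$, and $V_x^{-1}$ is dual to $V_x^1$. If $x$ lies over $0$, then
$$[V_x^0]=[h^n(Y),\omega].$$
\end{lem}

\begin{proof}
By \eqref{e:van}, $\psi_x(\sh)$ is a complex in positions $-1,0,1$, with last differential $\rho_x$. By Lemma \ref{l:model}(c), it is the sum of $Q_x[-1]$ and of a complex in positions $-1,0$. It is also self-dual, up to a twist.

In degree $b\neq n+1$, duality shows that the second summand also lies in positions $\geq0$, hence in position $0$. The part of degree $n+1$ is dual to that of degree $n-1$. So $\psi_x(\sh)$ is isomorphic to a complex with zero differential.

Its ranks are constant, since those of $Q_x$ and the Euler characteristics are. They are the ranks of the $E_2$-terms of the $\ell$-adic weight spectral sequence \cite{RZ}. The $\ell$-adic cohomology of a smooth fiber is the sum of $A$ and of $\van$, which lies in cohomological degree $n$. Removing $A$ gives the first assertions.

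Let $x$ lie over $0$. Put $M=h^n(Y_1)\oplus h^n(\on{Bl}_TY_2)$, and let $K\subset M$ be the kernel of $\rho_x$. By \eqref{e:van}, $K$ surjects onto the part of $\psi_x(\sh)$ of position $0$ and degree $n$, compatibly with the pairings. The kernel is the radical $K\cap K^\perp$, and has rank $b_{n-2}(Y_{12})$. This is also the rank of $K^\perp$, so the kernel is $K^\perp$. Therefore
$$[h^n(Y),\omega]+[V_x^0]=[M]=2[h^n(Y),\omega]+[\van(Y_1)]+[\van(Y_2)]+[h^{n-2}(T)].$$
The right-hand side is zero, by the choice of $Y_1,Y_2$ and by Sect. \ref{sss:ind}.
\end{proof}

\ssec{Transporting the determinant}

\sssec{}
Put $\CD=\Lambda^mV$. By Lemma \ref{l:limit}, $D_x:=\psi_x(\CD)$ lies in position $0$. It is a form of rank one, and $[D_x]=[V_x^0]$.

\begin{prop} \label{p:transport}
The forms $D_x$, $x\in\Sigma$, are isometric.
\end{prop}

For $x$ over $\infty$ we have $[D_x]=[\van(Y_3)]=0$. For $x$ over $0$ we have $[D_x]=[h^n(Y),\omega]$. So the proposition implies Theorem \ref{t:disc}. We now prove it.

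\sssec{Step 1}
In the Grothendieck ring of $\CC$,
$$[\Lambda^m V]=\sum_j(-1)^j[\Lambda^{m-j}\sh]\cdot[\on{Sym}^jA],$$
up to a twist. Hence the Euler characteristics of $\Gamma(\CD)$ and $\Gamma(\CD^{\otimes2})$, in each degree, are independent of $v$ and can be computed $\ell$-adically. By Lemma \ref{l:model}(a), they equal those of $\Gamma(\one)$.

The object $\CD$ is self-dual. Its dimension, an element of $\End_\CC(\one)=R$, equals $1$, as one sees on a fiber. So $\CD^{\otimes2}=\one\oplus\CD'$. We claim that $\Gamma(\CD')=0$.

Indeed, $\psi_x(\CD')=0$ for all $x$, so $\Gamma_c(\CD')\simeq\Gamma(\CD')$ by \eqref{e:tri}. These are summands of the two motives of a smooth variety, namely a fiber power of $\CY_U$. So they lie in position $0$. Their Euler characteristics vanish in every degree and every realization, which proves the claim.

The degree $2$ part of $\Gamma(\one)$ lies in position $-1$, because $U$ is affine. We conclude that
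\begin{equation} \label{e:noend}
\Hom_\CC(\CD,\CD\{1\})=\Hom_\CT(\one,\Gamma(\one)\{1\})=0.
\end{equation}

\sssec{Step 2}
We show that $\Gamma_c(\CD)\to\Gamma(\CD)$ vanishes in degree $0$.

The $m$-th fiber power of $\CY$ over $C$ has a projective resolution $\CZ$ that is an isomorphism over $U$ \cite{Ha}. It has dimension $mn+1$. It carries an ample class $\eta$ whose restriction to $\CZ_U$ is a multiple of the sum of the $m$ pullbacks of $\omega$.

By Sect. \ref{sss:V}, $\eta$ preserves the summand $\CD$ of $\sh^{\otimes m}$. By \eqref{e:noend}, it acts there by zero. The degree $0$ part of our map factors through $h^{mn}(\CZ)$, and the map from $\Gamma_c(\CD)$ to $h^{mn}(\CZ)$ is therefore killed by $\eta$. But $\eta:h^{mn}(\CZ)\to h^{mn+2}(\CZ)$ is invertible in $\CM$. So this map is zero.

\sssec{Step 3}
Let $D$ be the degree $0$ part of $\Gamma(\CD)$. The degree $0$ part of $\chi_x(\CD)$ is $D_x$. By Step 2 and \eqref{e:tri}, the map
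$$(r_x):D\to\bigoplus_xD_x$$
is split injective. So $D$ lies in $\CM$, and it has rank one by Step 1.

The form on $\CD$ gives a pairing $B:D^{\otimes2}\to\one$, since $\one$ is the degree $0$ part of $\Gamma(\one)$. By functoriality, $B=B_x\circ r_x^{\otimes2}$ for every $x$, where $B_x$ is the form on $D_x$.

Choose $s_x:D_x\to D$ with $\sum s_xr_x=1$, and put $u_x=s_xr_x\in R$. Each $u_x^2$, viewed as an endomorphism of $D^{\otimes2}$, factors through $B$. The $u_x^2$ generate the unit ideal of $R$. Hence $B$ has a left inverse, and is an isomorphism, since $D$ has rank one. So each $r_x$ is an isometry. \qed

\section{Averaging over monodromy} \label{s:av}

Here we show that averages of parallel transport are morphisms in $\CM$. We allow singular fibers, as is needed for shtukas.

\ssec{Statement of the result}

\sssec{}
Let $\phi$ be a function on a torsor under a profinite group. Suppose that $\phi$ is a matrix coefficient of a semisimple continuous $\ell$-adic representation. Its \emph{average} $\int\phi$ is its component along the constant functions. Under $\ol\BQ_\ell\simeq\BC$, this is the Haar integral over a maximal compact subgroup of the Zariski closure.

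\sssec{}
Let $C$ be a smooth connected curve, and let $\pi:Z\to C$ be separated and of finite type. Let $\CF\in\DM(Z)$ be constructible and of weight zero in the sense of \cite{Bo}. Put $\CF'=\underline{\Hom}(\CF,\pi^!\one)$, so that there is a pairing $\pi_!\CF\otimes\pi_!\CF'\to\one$.

Let $y,y'\in C(k)$. Let $M,M'$ be Chow motives over $k$, with morphisms
$$a:M\to(\pi_!\CF)_y,\qquad a':M'\to(\pi_!\CF')_{y'}.$$
Specialization maps $H_\ell(M)$ and $H_\ell(M')$ to the geometric generic stalks. For $u\in H_\ell(M)$ and $u'\in H_\ell(M')$, we get the function $g\mapsto\langle g\cdot a(u),a'(u')\rangle$ on the absolute Galois group of $k(C)$.

\begin{prop} \label{p:av}
This function is a matrix coefficient of a semisimple representation. There is a morphism $M\otimes M'\to\one$ in $\CM$ whose realization, for every $\ell\neq p$, is
$$u\otimes u'\mapsto\int\langle g\cdot a(u),a'(u')\rangle\,dg.$$
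\end{prop}

\begin{cor} \label{c:av}
Let $\CY\to C$ be smooth and projective. The average of the parallel transport $H_\ell(\CY_y)\to H_\ell(\CY_{y'})$, over the paths from $y$ to $y'$ in a given coset of an open normal subgroup, is the realization of a morphism in $\CM$ that does not depend on $\ell$.
\end{cor}

\begin{proof}
Let $C'\to C$ be the finite \'etale cover attached to the subgroup. Apply the proposition to $\CY\times_CC'$. The indicator function of the coset is a matrix coefficient between two points of $C'$.
\end{proof}

\ssec{Proof of Proposition \ref{p:av}}

\sssec{Step 1}
By \cite{Bo} and \cite{dJ}, $\CF$ is a retract of a finite sum of twists of direct images of $\one$ under proper maps $\CZ^\circ\to Z$. Here each $\CZ^\circ$ can be taken to be the preimage of $Z$ under a map from a smooth projective variety $\CZ$ to a compactification of $Z$ over $\ol C$.

This retraction and its transpose give maps from $\pi_!\CF$ and $\pi_!\CF'$ to the direct images of $\one$ from the $\CZ$, compatible with the pairings. Components that do not dominate $\ol C$ contribute nothing. So we may assume that $C$ is proper, that $Z$ is smooth, projective and connected of dimension $d+1$, that $\pi$ is surjective, and that $\CF$ is a twist of $\one$.

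\sssec{Step 2}
We use the decomposition theorem and relative hard Lefschetz \cite{BBD}. Let $i:Z_t\to Z$ be a general fiber. Its cohomology is a semisimple representation with a perfect pairing, which gives the first assertion. Let $\Inv\subset H_\ell(Z_t)$ be the invariants.

The map $i^*$ has image $\Inv$. Its transpose $i_*$ factors through the projection to $\Inv$, and is injective on $\Inv$. The composite $\varphi=i_*i^*$ is multiplication by the class of a fiber.

Composing $a$ with the Gysin map of the point $y$ gives a morphism of Chow motives $\hat a:M\to h(Z)\{1\}$. On cohomology it is the specialization of $a$, followed by $i_*$. Indeed, the Gysin map vanishes on the punctual summands of $\pi_*\BQ_\ell$. On a summand $j_*\mathcal L$, it is the natural map from the stalk to the coinvariants $H^2(C,j_*\mathcal L)$. Define $\hat a'$ in the same way.

If $\hat a(u)=\varphi(\alpha)$, then $i^*\alpha$ is the invariant component of $a(u)$, and the average in question is $\langle\alpha,\hat a'(u')\rangle$. So it suffices to find a morphism $\varphi^\dagger$ in $\CM$ with $\varphi\varphi^\dagger\varphi=\varphi$ for every $\ell$.

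\sssec{Step 3}
Let $\eta$ be ample on $Z$. For $0\leq j\leq d$, consider
$$T_j=\eta^{-j-1}\varphi\,\eta^j\in\End_\CM(h^{d-j}(Z)).$$
By Theorem \ref{t:R}, its characteristic polynomial is rational and independent of $v$. So the largest summand $F_j$ on which $T_j$ is invertible exists in $\CM$. It is self-dual up to a twist, since $T_j$ is self-adjoint for the pairing given by $\eta^{j+1}$.

We claim that $i^*$ maps $H_\ell(F_j)$ isomorphically onto the primitive part $I_j$ of $\Inv^{d-j}$. Put $\tau=i^*\eta^{-j-1}i_*\eta^j\in\End(\Inv^{d-j})$. Then $i^*$ identifies the invertible parts of $T_j$ and of $\tau$. The operator $\tau$ is self-adjoint for the pairing given by $\eta^j$, and $I_j$ is non-degenerate for this pairing. So it suffices to show that $\tau$ has image $I_j$.

The image is contained in $I_j$, because $i^*i_*=0$. Conversely, lift an element of $I_j$ to $\alpha\in H^{d-j}_\ell(Z)$. Then $\eta^{j+1}\alpha\in\ker(i^*)$.

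Let $P^r$ be the perverse cohomology sheaves of $\pi_*\BQ_\ell[d+1]$. In degree $d+1+r$, the quotient $\ker(i^*)/\on{im}(i_*)$ is $H^0(C,P^r)$. By relative hard Lefschetz, we can change $\alpha$ by an element of $\ker(i^*)$ so that $\eta^{j+1}\alpha\in\on{im}(i_*)$. Since $\eta^j:\Inv^{d-j}\to\Inv^{d+j}$ is bijective, $i^*\alpha$ then lies in the image of $\tau$. This proves the claim.

\sssec{Step 4}
Let $e:F\to h(Z)$ be the sum of the maps $\eta^s:F_j\to h(Z)$, for $0\leq s\leq j$. By Step 3, $i^*e$ is an isomorphism onto $\Inv$ for every $\ell$. So the pairing $e^t\varphi e$ on $F$ is $\ell$-adically non-degenerate.

As $F$ is self-dual, Theorem \ref{t:R} and the Cayley--Hamilton theorem show that this pairing is invertible in $\CM$. Take $\varphi^\dagger=e(e^t\varphi e)^{-1}e^t$. \qed

\section{Matrix coefficients of excursion operators} \label{s:sht}

In this section we prove Theorem \ref{t:main}(a), and we show that the averages of $m_\sfe$ against geometric local systems are motivated.

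\ssec{Reductions}

\sssec{}
Theorem \ref{t:main} can be checked after shrinking $X_0$. Indeed, the map between the groups $\hat\Pi$ is surjective, and it is compatible with $\theta_\iota$, by Chebotarev's theorem and uniqueness. We may also raise the level, since pullback of functions commutes with excursion operators. In particular, we assume that $X_0$ has an \'etale coordinate.

\sssec{}
Excursion operators are compatible with substituting words for the $\gamma_i$ \cite[Sect. 10]{VLaf}. An element of degree $r$ can be written as $\gamma\gamma_0^{r-1}$, with $\gamma$ and $\gamma_0$ of degree $1$. So it suffices to study $m_\sfe$ on tuples of elements of degree $1$.

Put $I=\{0,\dots,n\}$. By linearity, we may assume that
$$f(g_0^{-1}g_1,\dots,g_0^{-1}g_n)=\xi\bigl((g_i)\cdot x\bigr).$$
Here $x$ and $\xi$ are a rational vector and covector of $\boxtimes_{i\in I}V_{\lambda_i}$, invariant under the diagonal $\sG$. Let $d_i$ be the dimension of the Schubert variety of $\lambda_i$. We may assume that $x\neq0$, so that $\sum d_i$ is even.

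\ssec{The matrix coefficient as a pairing}

\sssec{}
Consider the stack of iterated shtukas bounded by the $\lambda_i$, with legs in the order $(1,\dots,n,0)$. Let $\CF$ be its Satake sheaf, and $\CF'$ the Verdier dual of $\CF$ relative to $X^I$. Let $\CH$ and $\CH'$ be their compactly supported direct images to $X^I$, in degree $0$. They are paired by the cup product.

By \cite{Xue}, these sheaves are ind-lisse. Together with the partial Frobenius maps, they carry an action of $\Weil(X)^I$.

\sssec{}
Fix $y\in X(k)$, and let $y'$ be its preimage under Frobenius. The stalks of a Weil sheaf are related by a map $F$ from $y$ to $y'$. The elements of degree $1$ in $\Weil(X)$ are the composites $p\circ F$, where $p$ is an \'etale path in $X$ from $y'$ to $y$.

Apply the creation map for $x$ to $\delta_b$, and then the partial Frobenius in the legs $1,\dots,n$. This gives a class $a\in\CH_{(y,y',\dots,y')}$.

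The annihilation map for $\xi$, followed by evaluation at $b'$, comes from a map from the convolved Satake sheaf to a sheaf supported at $b'$. Its Verdier dual is a class $a'\in\CH'_{(y,\dots,y)}$. Up to a non-zero rational factor, the definition of excursion operators reads
\begin{equation} \label{e:coef}
\tilde m(p_0,\dots,p_n):=\langle(p_i)\cdot a,a'\rangle=m_\sfe(p_0^{-1}p_1F,\dots,p_0^{-1}p_nF).
\end{equation}
Here $p_0$ is a loop at $y$, and $p_1,\dots,p_n$ are paths from $y'$ to $y$.

\sssec{} \label{sss:motivic}
These data come from motives. By \cite[Theorem C]{RS2}, equivariant mixed Tate motives on the affine Grassmannian over $\BF_q$ form the category of $\BQ$-representations of Deligne's modification of $\sG$. For every $\ell$, this equivalence realizes to geometric Satake. Thus $x$ and $\xi$ are morphisms between the unit and a twisted convolution of the motives $\on{IC}_{\lambda_i}$, taken in any order.

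Using the coordinate on $X_0$, the stack of shtukas maps smoothly to the product of $X^I$ and of the quotients of the Schubert varieties by jet groups. The sheaf $\CF$ is the realization of the pullback of $\boxtimes\on{IC}_{\lambda_i}$, twisted by $\frac12\sum d_i$; cf. \cite{RS1}. This motive has weight zero, and so does its restriction over any smooth curve in $X^I$. Indeed, its $*$- and $!$-restrictions to the smooth strata are Tate, and they are pure by the pointwise purity of $\on{IC}_{\lambda_i}$.

The partial Frobenius is a universal homeomorphism between the stacks for the orders $(1,\dots,n,0)$ and $(0,1,\dots,n)$. Its lift to the Satake sheaves is determined on the open strata. So this lift is a motivic isomorphism, multiplied by
\begin{equation} \label{e:half}
\nu=(q^{1/2})^{-(d_1+\dots+d_n)}.
\end{equation}

Therefore $\nu^{-1}a$ and $a'$ are realizations of motivic classes that do not depend on $\ell$. They are supported in a Harder--Narasimhan truncation that does not depend on the level. After raising the level, this truncation is a separated scheme of finite type.

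\ssec{Averages of the matrix coefficient}

\sssec{} \label{sss:Bertini}
Given finitely many $\ell$-adic local systems on $X^I$, possibly for different $\ell$, there is a smooth connected curve $C\subset X^I$ through two given points on which they all have the same monodromy groups as on $X^I$. Indeed, a compact $\ell$-adic Lie group has open Frattini subgroup. So it suffices that one connected finite \'etale cover stay connected over $C$, and this is Bertini's theorem.

We take $C$ through $(y,y',\dots,y')$ and $(y,\dots,y)$.

\sssec{Proof of Theorem \ref{t:main}(a)}
The class $a$ generates a finite-dimensional representation of $\pi_1(X)^I$. Choose $C$ with the same monodromy on it. Proposition \ref{p:av}, applied to the truncation over $C$, shows that $\tilde m$ is a matrix coefficient of a semisimple representation.

So $m_\sfe$ involves finitely many irreducible local systems on $X$. Frobenius permutes them, because $m_\sfe$ is invariant under conjugation. Irreducible local systems fixed by a power of Frobenius are representations of the degree $0$ part of $\CW_\sfe$ \cite[Sect. 5.2]{GLR}. Hence $m_\sfe$ is regular. \qed

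\begin{prop} \label{p:coef}
Let $\CY\to X$ be smooth and projective, and let $r_i\geq0$. Let the paths $p_i$ act on the cohomology of the fibers of $\CY$. For given $\ell,\ell'$, the two operators
$$\nu^{-1}\int\tilde m(p_0,\dots,p_n)\cdot p_0^{\otimes r_0}\otimes\dots\otimes p_n^{\otimes r_n}\;dp_0\cdots dp_n$$
are realizations of the same morphism in $\CM$.
\end{prop}

\begin{proof}
Choose $C$ as in Sect. \ref{sss:Bertini}, for the local systems generated by $a$ and by $\CY$, for both primes. The average can then be taken over paths in $C$.

Let $Z$ be the fiber product over $C$ of the truncation and of $r_i$ copies of the $i$-th pullback of $\CY$, for each $i$. Pull back the motive of Sect. \ref{sss:motivic} to $Z$. Apply Proposition \ref{p:av} to $\nu^{-1}a$ and $a'$, each tensored with the identity of the motive of the relevant product of fibers of $\CY$.

Pairings computed on the truncation agree with those on the whole stack. Since $\CH$ is ind-lisse, the Galois action on the specialized classes is the parallel transport in \eqref{e:coef}.
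\end{proof}

\section{Independence of $\ell$} \label{s:proof}

It remains to recover $m_\sfe$ from its averages. The argument is in the spirit of the Gromov--Vershik reconstruction of a metric measure space from the distances between random points.

\ssec{Proof of Theorem \ref{t:main}(b)}

\sssec{Step 1}
Identify $\sfe$ with $\BC$, and $\sfe'$ with $\sfe$ by means of $\iota$. Identify the two groups $\hat\Pi$ by means of $\theta_\iota$. We must show that $\mu:=m_\sfe-m_{\sfe'}$ vanishes on tuples of degree $1$.

This function factors through a finite type quotient $H$ of $\hat\Pi$. We may assume that $H^\circ$ is simply connected; see \cite[Sect. 3]{Dr} and \cite[Sect. 5.8]{GLR}. Then an automorphism of $H$ that acts trivially on $H\git H^\circ$ is conjugation by an element of $H^\circ$ \cite[Sect. 2]{Dr}.

By \cite{LLaf} and \cite{dJ}, irreducible local systems with finite order determinant on a curve are of geometric origin. So after shrinking $X_0$, there is a smooth projective $\CY_0\to X_0$ whose cohomology $V$ contains, over $X$, a faithful representation of $H$. The Frobenius traces on $V$ are the same for $\ell$ and $\ell'$. So the two versions of $V$ give the same character $\chi$ of the geometric subgroup of $\hat\Pi$.

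Let $H'\to H$ be a finite type quotient of the new $\hat\Pi$ whose geometric subgroup is the geometric monodromy group of $V$. The quotient of $H'$ by this subgroup is some $\BZ/e$. Let $K\subset H'(\BC)$ be a maximal compact subgroup. Put $\CK=K\times_{\BZ/e}\BZ$, and let $\CK_r$ be its part of degree $r$.

\sssec{Step 2}
By purity \cite{LLaf}, the semisimple part of a Frobenius element is $H'^\circ$-conjugate into $K$. So every Frobenius element defines a $K^\circ$-conjugacy class $\mathfrak c\subset\CK$, of the same degree and with the same image in $H'\git H'^\circ$. This class is the same for $\ell$ and $\ell'$, by Sect. \ref{sss:Drinf}. There are countably many such classes.

Consider the compact space
$$\Omega=\CK_1^n\times\CK_0^{\mathbb N}\times\prod_{\mathfrak c}\mathfrak c,$$
with the product of the invariant probability measures. We regard $\mu$ as a function of the first factor. Each word $w$ in the coordinates, of total degree $0$, gives a function $\chi(w)$ on $\Omega$. We claim that
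\begin{equation} \label{e:orth}
\int_\Omega\mu\cdot\chi(w_1)\cdots\chi(w_s)=0
\end{equation}
for all such words.

Consider the same integral with $m_\sfe$ in place of $\mu$. We rewrite it as an average over \'etale paths. Write the first $n$ coordinates as $p_0^{-1}p_iF$. A coordinate in $\CK_0$ becomes a loop at $y$.

The integral of a regular function over $\mathfrak c$ depends only on the image of $\mathfrak c$ in $H'\git H'^\circ$. So a coordinate in $\mathfrak c$ can be replaced by $p^{-1}F_zp$. Here $F_z$ is the Frobenius of a closed point, acting on the fiber at a point $z\in X(k)$ above it. The path $p$ goes from $y$ to $z$, and runs over a coset of the kernel of $\pi_1(X)\to\pi_0(H')$.

Each $\chi(w_j)$ is now the trace of a product of parallel transports and of Frobenius maps between fibers of $\CY$. The Frobenius maps are algebraic, and the inverse of a parallel transport is its transpose.

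Average over $(p_0,\dots,p_n)$ by Proposition \ref{p:coef}, and over each of the other paths by Corollary \ref{c:av}. We find that the integral is $\nu$ times the $\ell$-component of an element of $R$. The integral for $m_{\sfe'}$ is $\nu$ times the $\ell'$-component of the same element. Theorem \ref{t:R} gives \eqref{e:orth}.

\sssec{Step 3}
Let $\Phi$ be the map on $\Omega$ whose coordinates are all the functions $\chi(w)$. Let $\mathbf g\in\Omega$ be a point whose coordinates in $\CK_0^{\mathbb N}$ are dense in $\CK_0$; this holds almost everywhere. We claim that $\mu$ is constant on the fiber of $\Phi$ through $\mathbf g$.

Let $\Phi(\mathbf g')=\Phi(\mathbf g)$. Consider the closed subgroup of $\CK\times_\BZ\CK$ generated by the pairs of corresponding coordinates. It surjects onto the first factor. On its degree $0$ part we have $\chi(g)=\chi(g')$. Since $\chi$ is a faithful character of the compact group $\CK_0$, it follows that $g=1$ if and only if $g'=1$.

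So this subgroup is the graph of an injective endomorphism $\alpha$ of $\CK$ that preserves degrees. Since $\CK_0$ is a compact Lie group, $\alpha$ is an automorphism. It sends $\mathbf g$ to $\mathbf g'$, and therefore preserves every class $\mathfrak c$.

The center of $K$ is finite, so $\alpha$ fixes the central element $(1,er)$ for some $r>0$. Hence it induces an automorphism of $H''=H'\times_{\BZ/e}\BZ/er$, which is again a quotient of $\hat\Pi$. This automorphism fixes the Frobenius elements in $H''\git H''^\circ$, and these are Zariski dense. So it acts trivially on $H''\git H''^\circ$.

In particular, it fixes all characters of $H''$. It therefore descends to $H$, and acts trivially on $H\git H^\circ$. By Step 1, it acts on $H$ as a conjugation by an element of $H^\circ$. Since $\mu$ is invariant under conjugation, $\mu(\mathbf g')=\mu(\mathbf g)$.

\sssec{Step 4}
The algebra generated by the $\chi(w)$ is stable under complex conjugation, because $\ol{\chi(w)}=\chi(w^{-1})$. By \eqref{e:orth} and the Stone--Weierstrass theorem, the conditional expectation of $\mu$ with respect to $\Phi$ is zero. By Step 3, this conditional expectation equals $\mu$ almost everywhere.

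So $\mu$ vanishes on $\CK_1^n$, which is Zariski dense in the tuples of degree $1$. \qed

\ssec{Proof of the corollaries}

\sssec{Proof of Corollary \ref{c:rat}}
By \cite[Sect. 5]{GLR}, $\Exc(X,\sG)$ is the algebra of invariant functions on the scheme of homomorphisms $\CW_\sfe\to\sG$, with the prescribed bound on ramification. The isomorphisms $\theta_\iota$ induce semilinear isomorphisms $\iota_*$ between these algebras. The model $\Exc(X,\sG)_\BQ$ is obtained from them by descent.

For $f$ defined over $\BQ$ and $\gamma\in\CW_\sfe^n(\sfe)$, let $\on{exc}(f,\gamma)$ be the function $\sigma\mapsto f(\sigma(\gamma))$. These elements span $\Exc(X,\sG)$, and
$$\iota_*\on{exc}(f,\gamma)=\on{exc}(f,\theta_\iota(\gamma)).$$
The matrix coefficients of $\on{exc}(f,\gamma)$ are the numbers $m_\sfe(\gamma)$. This is the definition of the action when $\gamma\in\Weil(X)^n$, and it follows in general by regularity.

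By Theorem \ref{t:main}(b), the action intertwines $\iota_*$ with $\iota$. Taking $\sfe'=\sfe$, we see that elements of $\Exc(X,\sG)_\BQ$ act by matrices fixed by $\on{Aut}(\sfe/\Lambda)$, hence with entries in $\Lambda$. Taking $\sfe'$ arbitrary, we see that these matrices do not depend on $\ell$.

If the half-sum of positive roots is a weight, all the $d_i$ are even. Then \eqref{e:half} is rational, and the condition on the square roots is not needed. \qed

\sssec{Proof of Corollary \ref{c:cusp}}
The space of cusp forms is finite-dimensional and defined over $\BQ$. By Theorem \ref{t:main}(a), the operators $S_{f,\gamma}$ on it are defined for all $\gamma\in\CW_\sfe^n(\sfe)$. They span the same algebra $\mathcal B$ as those with $\gamma$ in the Weil group. The summand $\mathfrak H_\sigma$ is their generalized eigenspace for the eigenvalues $f(\sigma(\gamma))$.

By Theorem \ref{t:main}(b), $\iota S_{f,\gamma}\iota^{-1}=S_{f,\theta_\iota(\gamma)}$ for rational $f$. This gives $\iota(\mathfrak H_\sigma)=\mathfrak H_{\sigma^\iota}$. In particular, $\mathfrak H_\sigma$ has a finite orbit under $\on{Aut}(\sfe/\BQ(q^{1/2}))$, so it is defined over a number field. This proves (a).

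For (b), identify $\sfe$ with $\BC$. Complex conjugation fixes $q^{1/2}$, so it preserves $\mathcal B$.

The algebra $\mathcal B$ is also stable under transposition for the bilinear Petersson pairing. Indeed, Verdier duality exchanges creation and annihilation, and the pairing between $\CH$ and $\CH'$ is invariant under $\Weil(X)^I$; cf. \cite[Sects. 5 and 9]{VLaf}. So the transpose of an excursion operator is the excursion operator for the dual Satake data and the inverse Weil elements.

Thus $\mathcal B$ is a commutative algebra stable under Hermitian adjunction. Its elements are normal operators, and (b) follows. \qed

\end{document}
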